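\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, mathtools, booktabs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vocab}[1]{\emph{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\sym}[1]{\mathfrak{S}_{#1}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\arm}{arm}
\DeclareMathOperator{\leg}{leg}
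\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title[Column swaps and the lattice diagram conjectures]{Column swaps and the lattice diagram conjectures for punctured partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deleting a box $u$ from a partition $\mu$ of $n+1$ leaves a lattice diagram, and the derivatives of its determinant span a bigraded $\sym{n}$-module $M_{\mu/u}$. In 1999, F.~Bergeron, N.~Bergeron, Garsia, Haiman, and Tesler conjectured that $M_{\mu/u}$ consists of one regular representation for each box weakly northeast of $u$, and they conjectured its expansion in Macdonald polynomials. We prove both conjectures and give a positive formula for the character as a sum over fillings. The proof has two parts: (1) a three-term identity for swapping adjacent columns of a punctured filling, which straightens the sum over fillings into Macdonald polynomials, and (2) a decomposition of the Garsia--Haiman module over its last pair of variables.
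\end{abstract}

\maketitle

\section{Introduction}

A \emph{lattice diagram} is a set $D$ of $n$ boxes $(c,r)\in\mathbb{Z}_{\geq0}^2$, where $c$ is the column and $r$ is the row. Its determinant is
\[
\Delta_D=\det\left(x_i^{c}y_i^{r}\right)_{1\le i\le n,\ (c,r)\in D}.
\]
The partial derivatives of $\Delta_D$ of all orders span a bigraded $\sym{n}$-module $M_D$ over $\CC$. We write $C_D(\mathbf{z};q,t)$ for its Frobenius series, with $q$ recording the degree in $x$ and $t$ the degree in $y$. When $D$ is a partition, Haiman's $n!$ theorem \cite{Hai01} says that $M_D$ is a regular representation and that $C_D$ is the modified Macdonald polynomial $\Ht_D$.

The \emph{punctured partitions} $\mu/u=\mu\setminus\{u\}$ were introduced in \cite{BBGHT99} to explain the Pieri rule for $\Ht_\mu$ by representation theory. In all that follows, $\mu$ is a partition of $N=n+1$ with column heights $h_0\ge\dots\ge h_{w-1}>0$. Boxes are ordered coordinatewise. The \vocab{corners} of $\mu$ are its maximal boxes, and the \vocab{shadow} of $u$ is $\{v\in\mu: v\ge u\}$. For a corner $s\ge u$, set
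\[
\kappa_s(u)=\prod_{\substack{u\le v<s\\ v\text{ in the row of }s}}\frac{t^{\leg(v)}-q^{\arm(v)+1}}{t^{\leg(v)}-q^{\arm(v)}}
\prod_{\substack{u\le v<s\\ v\text{ in the column of }s}}\frac{q^{\arm(v)}-t^{\leg(v)+1}}{q^{\arm(v)}-t^{\leg(v)}}.
\]
We prove two theorems. The first settles the main conjectures of \cite{BBGHT99} on punctured partitions.

\begin{theorem}\label{thm:main}
For every $u\in\mu$, the module $M_{\mu/u}$ is a direct sum of $k$ regular representations of $\sym{n}$, where $k$ is the size of the shadow of $u$. Moreover,
\begin{equation}\label{eq:main}
C_{\mu/u}=\sum_{\text{corners }s\ge u}\kappa_s(u)\,\Ht_{\mu/s}.
\end{equation}
\end{theorem}

\begin{remark}
The bound $\dim M_{\mu/u}\le k\cdot n!$ is proved in \cite{BBGHT99}, where \eqref{eq:main} is also shown to be equivalent to a four-term recursion. The part of degree zero in $y$ is treated in \cite{ABB02}. The cases in which $u$ is a corner or $u=(0,0)$ follow from the $n!$ theorem. We know of no earlier proof for a general box.
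\end{remark}

The second theorem replaces the rational functions in \eqref{eq:main} by a positive sum. Let $v=(c,r)\in\mu$, and let $k$ be the length of row $r$. Move the first $k$ columns of $\mu$ to the right end, so that the heights become $(h_k,\dots,h_{w-1},h_0,\dots,h_{k-1})$. Let $\mathcal{F}(v)$ be the set of fillings of this shape that have $\infty$ at the bottom of the former column $c$ and positive integers elsewhere. The statistics $\inv$ and $\maj$ are recalled in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:fillings}
For every $u=(c_0,r_0)\in\mu$,
\begin{equation}\label{eq:fillings}
C_{\mu/u}=\sum_{v=(c,r)\ge u}t^{\,r-r_0}\sum_{T\in\mathcal{F}(v)}q^{\inv(T)}t^{\maj(T)}\mathbf{z}^T.
\end{equation}
\end{theorem}

\begin{remark}
The idea behind \eqref{eq:fillings} comes from Dantas e Moura and Mandelshtam \cite{DM26}. They swap two columns of a filling whose basement is prescribed, and obtain a three-term identity by recording whether the basement entries move with the columns. We prescribe a single bottom entry instead, and let it play the role of the missing box. The underlying column exchange is due to Kim, Lee, and Oh \cite{KLO22}. Fillings of more general diagrams were also studied by Bandlow \cite{Ban07}.
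\end{remark}

\begin{remark}
Bergeron and Garsia \cite{BG99} predicted how the modules $M_{\mu/s}$ intersect when $s$ runs over the corners. These intersections, and Butler's conjecture, are the subject of the recent papers \cite{GKX26,GKSX26,KM26}. Our intermediate statement \eqref{eq:fiber-splitting} is a geometric form of that prediction, and we claim no priority for it. To reach boxes that are not corners, we determine the full action of the last pair of variables on $M_\mu$. We deduce everything we need from Haiman's theorems.
\end{remark}

Section~\ref{sec:prelim} collects the facts we use about fillings and Hilbert schemes. In Section~\ref{sec:swap}, we swap columns to show that the right sides of \eqref{eq:main} and \eqref{eq:fillings} agree. In Section~\ref{sec:splitting}, we split the Procesi bundle near a fiber of the nested Hilbert scheme. Section~\ref{sec:characters} uses this splitting to compute $C_{\mu/u}$ and finishes both proofs.

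\section{Preliminaries}\label{sec:prelim}

For a box $u=(c,r)$, write $m_u=x^cy^r$ and $\chi_u=q^ct^r$. We write $\ch$ for the bigraded Hilbert series and $\Frob$ for the bigraded Frobenius series. The symbol $[a>b]$ is $1$ if $a>b$ and $0$ otherwise.

\subsection{Fillings and the Pieri rule}

A \vocab{composition} $\gamma=(\gamma_0,\dots,\gamma_{w-1})$ has positive parts, and its diagram is $\dg(\gamma)=\{(p,r):0\le r<\gamma_p\}$. Exchanging $\gamma_p$ and $\gamma_{p+1}$ gives $s_p\gamma$. For $u=(p,r)$, set $\leg(u)=\gamma_p-r-1$ and
\[
\arm(u)=\#\{p'>p: r<\gamma_{p'}\le\gamma_p\}+\#\{p'<p: r\le\gamma_{p'}<\gamma_p\}.
\]
For $\gamma=(h_0,\dots,h_{w-1})$ these are the usual leg and arm in $\mu$. The box $(p,r)$ \vocab{attacks} the boxes $(p',r)$ with $p'>p$ and the boxes $(p',r-1)$ with $p'<p$.

A \vocab{filling} is a map $T\colon\dg(\gamma)\to\{1<2<\dots<\infty\}$. Put $\mathbf{z}^T=\prod_uz_{T(u)}$, with $z_\infty=1$. A box $(p,r)$ with $r\ge1$ is a \vocab{descent} if $T(p,r)>T(p,r-1)$. As in \cite{HHL05,HHL08}, let
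\begin{align*}
\maj(T)&=\sum_{\text{descents }u}(\leg(u)+1),\\
\inv(T)&=\#\{(u,v):u\text{ attacks }v,\ T(u)>T(v)\}-\sum_{\text{descents }u}\arm(u).
\end{align*}
Thus the \vocab{weight} $\wt(T)=q^{\inv(T)}t^{\maj(T)}$ has a factor $q$ for each inverted attacking pair and a \vocab{descent factor} $t^{\leg(u)+1}q^{-\arm(u)}$ for each descent $u$.

\begin{definition}
Let $F_\gamma$ be the sum of $\wt(T)\mathbf{z}^T$ over the fillings of $\dg(\gamma)$ with no entry $\infty$. Let $G_{\gamma,p}$ be the same sum over the \vocab{punctured fillings}, in which $\infty$ occurs at $(p,0)$ and nowhere else.
\end{definition}

The formula of Haglund, Haiman, and Loehr \cite{HHL05} and the dual Pieri rule \cite{GH95} read
\begin{equation}\label{eq:known}
\Ht_\mu=F_{(h_0,\dots,h_{w-1})},\qquad
p_1^\perp\Ht_\mu=\sum_{\text{corners }s}\kappa_s(0,0)\,\Ht_{\mu/s}.
\end{equation}
Translating the shadow of $u$ to the origin gives a partition $\tau$ and changes no arms or legs. Hence the $\kappa_s(u)$ are the Pieri coefficients of $\tau$.

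\subsection{Hilbert schemes}

Let $S=\CC[x_1,y_1,\dots,x_n,y_n]$. Let $H_n$ be the Hilbert scheme of $n$ points in $\CC^2$, and let $B_n$ be its tautological bundle, with fiber $\CC[x,y]/I$ at $I$. The variety $H_n$ is smooth of dimension $2n$ and is projective over $\Spec S^{\sym{n}}$, with $\det B_n$ ample. For $n\ge1$, the ideals supported at the origin form a subvariety of dimension $n-1$ (see \cite{Hai01}). Let $X_n$ be the reduced fiber product of $H_n$ and $\Spec S$ over $\Spec S^{\sym{n}}$. The \vocab{Procesi bundle} $P_n$ is the direct image of $\OO_{X_n}$ on $H_n$.

Consider the tuples $(\mathsf{p}_1,\dots,\mathsf{p}_n,\mathsf{a}_1,\dots,\mathsf{a}_{l+m})$ of points of $\CC^2$, where $\mathsf{p}_i=(x_i,y_i)$, such that
\[
\mathsf{a}_k\in\{\mathsf{p}_1,\dots,\mathsf{p}_n\}\ \text{ for }k\le l,
\qquad
\mathsf{a}_k\in\{\mathsf{p}_1,\dots,\mathsf{p}_n,0\}\ \text{ for }k>l.
\]
They form a union of linear subspaces. Let $Z_n^{l,m}$ be its reduced coordinate ring, a finitely generated graded $S$-module. For $m=0$ this is Haiman's polygraph ring.

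\begin{theorem}[{\cite{Hai01,Hai02,BKR01}}]\label{thm:haiman}
The following hold.
\begin{enumerate}
\item[(a)] The variety $X_n$ is normal, $P_n$ is locally free of rank $n!$, and $P_n^*\cong P_n\otimes(\det B_n)^{-1}$. The fiber of $P_n$ at the monomial ideal $I_\lambda$ is $R_\lambda=S/\Ann(\Delta_\lambda)$, where $S$ acts on $\Delta_\lambda$ by differentiation, and $\Frob R_\lambda=\Ht_\lambda$.
\item[(b)] The natural map $Z_n^{l,0}\to R\Gamma(H_n,P_n\otimes B_n^{\otimes l})$ is an isomorphism.
\item[(c)] The functor $\Phi=R\Gamma(H_n,P_n\otimes-)$ is an equivalence between the bounded derived categories of coherent sheaves on $H_n$ and of finitely generated $S\rtimes\sym{n}$-modules. Its inverse is $\Psi=(P_n^*\otimes^L_S-)^{\sym{n}}$.
\item[(d)] The ring $Z_n^{l,m}$ is free over $\CC[y_1,\dots,y_n]$.
\end{enumerate}
\end{theorem}

Part (d) is a case of the strong form of the polygraph theorem \cite[Section~4]{Hai01}. That theorem gives freeness over $\CC[y_1,\dots,y_N]$ for the arrangement denoted there by $Y(1,1,l)\subseteq Z(N,l+m)$. This is the union of the components on which $\mathsf{a}_1,\dots,\mathsf{a}_l$ are not assigned to one chosen point, cut by the equation $x=0$ for that point. It is the product of our arrangement with the line of translations in $y$, and (d) follows on setting the $y$-coordinate of the chosen point to zero.

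The \vocab{nested Hilbert scheme} $W$ parametrizes pairs $I_N\subset I_n$ of ideals of colengths $N$ and $n$. It is smooth and irreducible of dimension $2N$ \cite{Che98}. We use the same names for bundles and their pullbacks to $W$. There is an exact sequence
\begin{equation}\label{eq:L}
0\to L\to B_N\to B_n\to0,
\end{equation}
where the line bundle $L$ has fiber $I_n/I_N$. Let $\pi\colon W\to H_N\times\CC^2$ record $I_N$ and the support $(x_N,y_N)$ of $I_n/I_N$. The reduced scheme $X_n\times_{H_n}W$ maps properly and birationally onto the normal variety $X_N$. Therefore
\begin{equation}\label{eq:push}
\pi_*P_n=P_N,
\end{equation}
where $P_N$ is regarded as a sheaf on $H_N\times\CC^2$ through the action of $x_N$ and $y_N$.

We use the Hilbert--Burch theorem, the acyclicity lemma, and the new intersection theorem from \cite{BH98}. The last says that if a complex of vector bundles has $k+1$ terms, then each component of the support of its homology has codimension at most $k$. Bott's formula and Beilinson's spectral sequence can be found in \cite{OSS80}.

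\section{Swapping columns in punctured fillings}\label{sec:swap}

Fix a composition $\gamma$ and an index $p$ with $h\coloneqq\gamma_p\ge\gamma_{p+1}\eqqcolon k$. Put $\gamma'=s_p\gamma$ and
\begin{equation}\label{eq:xi}
\xi=t^{h-k}q^{-A-1},\qquad
A=\#\{p'>p+1:k<\gamma_{p'}\le h\}+\#\{p'<p:k\le\gamma_{p'}<h\}.
\end{equation}
The following is the analogue, for punctured fillings, of the two identities of \cite{DM26}.

\begin{theorem}\label{thm:three-term}
We have $F_\gamma=F_{\gamma'}$, and $G_{\gamma,p'}=G_{\gamma',p'}$ for $p'\notin\{p,p+1\}$. Moreover,
\begin{equation}\label{eq:three-term}
G_{\gamma,p}+G_{\gamma,p+1}=G_{\gamma',p}+G_{\gamma',p+1}
=\frac{1-q\xi}{1-\xi}\,G_{\gamma',p+1}+\frac{q-\xi}{1-\xi}\,G_{\gamma,p+1}.
\end{equation}
\end{theorem}

\begin{proof}
Suppose first that $h>k$. Fix the entries outside columns $p$ and $p+1$, and fix the multiset of entries in each row of these two columns. All fillings of $\gamma$ or $\gamma'$ with these data receive the same factor from attacking pairs with a box in another column, from descents in other columns, and from descents above row $k$. We discard this common factor.

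The remaining descent factors are read off from the definition of the arm. In a row $r$ with $1\le r<k$, the short column has the same factor $f=f_r$ in both shapes, and the tall column has $\xi f$ in both. In row $k$, the tall column has $q\xi$ in $\gamma$ and $\xi$ in $\gamma'$.

For $r<k$, sum the weight of the rows $\ge r$ over all orders of the rows above $r$. If row $r$ has distinct entries, we get a vector $\mathbf{v}_r$ with four coordinates: the sums for $\gamma$ with row $r$ increasing and decreasing, followed by the same two sums for $\gamma'$. If the entries are equal, we get one sum for each shape. We claim that the totals for the two shapes agree, and that in the first case $\mathbf{v}_r$ lies in the span of
\[
\ee_1=(1,q\mid1,q),\qquad \ee_2=(\xi,1\mid1,\xi).
\]

We prove the claim by descending induction on $r$. Let $c\le d$ be the entries of row $r$. Say that an entry $e$ has class $\mathsf{L}$ if $e\le c$, class $\mathsf{M}$ if $c<e\le d$, and class $\mathsf{H}$ if $e>d$.

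For $r=k-1$, let $e$ be the entry in row $k$. An order $(c',d')$ of row $r$ has weight $q^{[c'>d']}(q\xi)^{[e>c']}$ in $\gamma$ and $q^{[c'>d']+[e>c']}\xi^{[e>d']}$ in $\gamma'$. These agree if $c=d$. If $c<d$, they give $\mathbf{v}_r=\ee_1$, $q\ee_2$, or $q\xi\ee_1$, according as $e$ has class $\mathsf{L}$, $\mathsf{M}$, or $\mathsf{H}$.

For $r<k-1$, placing $(c',d')$ under $(a,b)$ multiplies the weight by
\[
q^{[c'>d']+[b>c']}f_{\mathrm{left}}^{[a>c']}f_{\mathrm{right}}^{[b>d']},
\]
where $(f_{\mathrm{left}},f_{\mathrm{right}})$ is $(\xi f,f)$ in $\gamma$ and $(f,\xi f)$ in $\gamma'$, with $f=f_{r+1}$. Table~\ref{table:transfer} lists these multipliers for $c<d$.

\begin{table}[htbp]
\centering
\begin{tabular}{ccccc}
\toprule
&\multicolumn{2}{c}{shape $\gamma$}&\multicolumn{2}{c}{shape $\gamma'$}\\
classes of $(a,b)$&$(c,d)$&$(d,c)$&$(c,d)$&$(d,c)$\\
\midrule
$\mathsf{LL}$&$1$&$q$&$1$&$q$\\
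$\mathsf{MM}$&$q\xi f$&$qf$&$qf$&$q\xi f$\\
$\mathsf{HH}$&$q\xi f^2$&$q^2\xi f^2$&$q\xi f^2$&$q^2\xi f^2$\\
\midrule
$\mathsf{LM}$&$q$&$qf$&$q$&$q\xi f$\\
$\mathsf{ML}$&$\xi f$&$q$&$f$&$q$\\
$\mathsf{LH}$&$qf$&$q^2f$&$q\xi f$&$q^2\xi f$\\
$\mathsf{HL}$&$\xi f$&$q\xi f$&$f$&$qf$\\
$\mathsf{MH}$&$q\xi f^2$&$q^2f$&$q\xi f^2$&$q^2\xi f$\\
$\mathsf{HM}$&$q\xi f$&$q\xi f^2$&$qf$&$q\xi f^2$\\
\bottomrule
\end{tabular}
\medskip
\caption{The multiplier for each order of a row $c<d$ placed under $(a,b)$.}
\label{table:transfer}
\end{table}

If $a$ and $b$ have the same class, then $\mathbf{v}_r$ is the common total for row $r+1$ times $\ee_1$, $qf\ee_2$, or $q\xi f^2\ee_1$. Otherwise the linear map $\mathbf{v}_{r+1}\mapsto\mathbf{v}_r$ satisfies
\begin{align*}
\{\mathsf{L},\mathsf{M}\}&\colon& \ee_1&\mapsto q\ee_1+qf\ee_2,& \ee_2&\mapsto\xi f\ee_1+q\ee_2,\\
\{\mathsf{L},\mathsf{H}\}&\colon& \ee_1&\mapsto qf(1+\xi)\ee_1,& \ee_2&\mapsto\xi f(1+q)\ee_1,\\
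\{\mathsf{M},\mathsf{H}\}&\colon& \ee_1&\mapsto q\xi f^2\ee_1+q^2f\ee_2,& \ee_2&\mapsto q\xi f\ee_1+q\xi f^2\ee_2.
\end{align*}
If $c=d$, the same computation applies with only the columns headed $(c,d)$ retained. The class $\mathsf{M}$ is then empty, so only $\ee_1$ arises and the totals agree. This proves the claim.

Now take $r=0$ and sum over the fixed data. Equality of the totals gives every assertion but the last equality in \eqref{eq:three-term}. For that one, note that a bottom row containing $\infty$ is increasing exactly when $\infty$ is in column $p+1$. Both $\ee_1$ and $\ee_2$, written as $(v_1,v_2\mid v_3,v_4)$, satisfy
\[
(1-\xi)(v_1+v_2)=(1-q\xi)v_3+(q-\xi)v_1,
\]
which is the required relation.

Finally, suppose that $h=k$. Then $\gamma'=\gamma$ and $\xi=q^{-1}$, and we must show that $G_{\gamma,p}=qG_{\gamma,p+1}$. The descent factors of the two columns are again $(\xi f,f)$, so the left half of the table applies. The top row, if its entries are distinct, gives the vector $(1,q)$. The left halves of $\ee_1$ and $\ee_2$ are both proportional to $(1,q)$. By the same induction, so is the vector of every row with distinct entries.
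\end{proof}

\begin{remark}
The identity $F_\gamma=F_{\gamma'}$ is \cite[Theorem~5.1.1]{HHL08}. The proof above is a linear form of the pair of bijections in \cite{KLO22,DM26}. Its inductive step is a relation of Yang--Baxter type; compare \cite{BW22}.
\end{remark}

\subsection{Straightening}

Theorem~\ref{thm:three-term} pushes the puncture to the right. When it reaches the last column, we obtain a Macdonald polynomial. This is the cycling rule of \cite{KLO22}.

\begin{lemma}\label{lem:cycle}
We have $G_{\gamma,w-1}=F_{\delta}$, where $\delta=(\gamma_{w-1}-1,\gamma_0,\dots,\gamma_{w-2})$ and a zero part is omitted.
\end{lemma}

\begin{proof}
The box containing $\infty$ is in no inverted pair, and the box above it is not a descent. Delete it, lower the rest of the last column by one row, and move that column to the left end. This preserves attacking pairs, descents, and legs. It also preserves the arms of descents, because $r<\gamma_{w-1}\le\gamma_p$ is equivalent to $r\le\gamma_{w-1}-1<\gamma_p$, and $r\le\gamma_p<\gamma_{w-1}$ is equivalent to $r-1<\gamma_p\le\gamma_{w-1}-1$.
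\end{proof}

\begin{definition}
Let $J$ be a set of columns of $\mu$. Arrange the columns so that those in $J$ come last, let $\gamma$ be the resulting composition, and set
\[
K(J)=\sum_{p\ge w-|J|}G_{\gamma,p}.
\]
We call $J$ \vocab{admissible} if $c\in J$ and $h_{c+1}=h_c$ imply $c+1\in J$.
\end{definition}

By Theorem~\ref{thm:three-term}, $K(J)$ does not depend on the arrangement. For distinct columns $b$ and $c$, put
\[
Y_c=q^ct^{h_c-1},\qquad \zeta_{cb}=\frac{qY_c-Y_b}{Y_c-Y_b}.
\]
Let $\Ht^{(c)}=\Ht_{\mu/s}$ if the top box $s$ of column $c$ is a corner, and let $\Ht^{(c)}=0$ otherwise.

\begin{proposition}\label{prop:straighten}
If $J$ is admissible, then
\begin{equation}\label{eq:straighten}
K(J)=\sum_{c\in J}\Ht^{(c)}\prod_{b\in J\setminus\{c\}}\zeta_{cb}.
\end{equation}
\end{proposition}

\begin{proof}
For $|J|\le1$, use Lemma~\ref{lem:cycle}, sort the columns by Theorem~\ref{thm:three-term}, and apply \eqref{eq:known}.

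Otherwise, let $c<c'$ be the two smallest elements of $J$, and let $J_0=J\setminus\{c,c'\}$. Arrange $J$ in increasing order and apply \eqref{eq:three-term} to the adjacent columns $c$ and $c'$. By admissibility, the number $A$ in \eqref{eq:xi} counts the columns $b$ with $c<b<c'$, so $\xi=Y_c/Y_{c'}$. Since $\zeta_{cc'}+\zeta_{c'c}=1+q$, we get
\begin{equation}\label{eq:K-recursion}
K(J)=\zeta_{cc'}K(J_0\cup\{c\})+\zeta_{c'c}K(J_0\cup\{c'\})-qK(J_0).
\end{equation}
The three sets on the right are admissible, except for $J_0\cup\{c\}$ when $h_c=h_{c'}$. In that case $c'=c+1$ and $\zeta_{cc'}=0$.

It remains to check that the right side of \eqref{eq:straighten} satisfies \eqref{eq:K-recursion}. For the terms indexed by $c$ and $c'$ this is immediate. For $b\in J_0$ it is the identity
\[
\zeta_{bc}\zeta_{bc'}=\zeta_{cc'}\zeta_{bc}+\zeta_{c'c}\zeta_{bc'}-q.
\]
As functions of $Y_b$, the two sides are bounded at infinity, have the same simple poles and residues, and equal $1$ at $Y_b=0$.
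\end{proof}

\begin{proposition}\label{prop:agree}
The right sides of \eqref{eq:main} and \eqref{eq:fillings} are equal.
\end{proposition}

\begin{proof}
The right side of \eqref{eq:fillings} is $\sum_{r\ge r_0}t^{r-r_0}K(J_r)$, where $J_r=\{b\ge c_0:h_b>r\}$ is admissible. Let $s=(c,r_0+k)$ be a corner in the shadow of $u$. Let $a_l$ be the arm of the box $l$ steps below $s$, so that $a_0=0$. By \eqref{eq:straighten}, the coefficient of $\Ht_{\mu/s}$ is
\[
\Big(\prod_{c_0\le b<c}\zeta_{cb}\Big)\sum_{l=0}^kt^{k-l}\rho_l,\qquad\text{where}\quad\rho_l=\prod_{a=1}^{a_l}\zeta_{c,c+a}.
\]
For $b<c$, we have $Y_b/Y_c=t^{\leg(v)}q^{-\arm(v)}$, where $v$ is the box of column $b$ in the row of $s$. Hence the first factor is the row product in $\kappa_s(u)$.

For $a_{i-1}<a\le a_i$, we have $Y_{c+a}/Y_c=q^at^{-i}$. The product $\rho_l$ therefore telescopes to
\[
\rho_l=q^{a_l}\prod_{i=1}^l\frac{q^{a_{i-1}}-t^i}{q^{a_i}-t^i}.
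\]
Put $\sigma_l=\prod_{i=1}^l(q^{a_i}-t^{i+1})/(q^{a_i}-t^i)$. Then $\rho_0=\sigma_0=1$ and $\rho_l=\sigma_l-t\sigma_{l-1}$ for $l\ge1$. Thus $\sum_lt^{k-l}\rho_l=\sigma_k$, which is the column product in $\kappa_s(u)$.
\end{proof}

\begin{example}
Let $\mu=(2,1)$ and $u=(0,0)$. The boxes $(0,0)$, $(1,0)$, and $(0,1)$ contribute
\[
G_{(2,1),0}=q(s_2+s_{11}),\qquad G_{(2,1),1}=s_2+ts_{11},\qquad tG_{(1,2),1}=t(s_2+qs_{11})
\]
to \eqref{eq:fillings}. Their sum is
\[
(1+q+t)s_2+(q+t+qt)s_{11}=\frac{t-q^2}{t-q}\Ht_{11}+\frac{q-t^2}{q-t}\Ht_2.
\]
\end{example}

\section{Splitting the Procesi bundle}\label{sec:splitting}

\subsection{A vanishing theorem}

We first extend Theorem~\ref{thm:haiman}(b) to $W$, by adapting the method of \cite{Hai02}. Let $W_0\subset W$ be the locus $x_N=y_N=0$. Translation gives $W\cong W_0\times\CC^2$, compatibly with all our bundles. Put
\[
\mathcal{E}_{l,m}=P_n\otimes B_n^{\otimes l}\otimes B_N^{\otimes m}.
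\]
A polynomial in the points $\mathsf{p}_i$ and $\mathsf{a}_k$ defines a section of $\mathcal{E}_{l,m}$ on $W_0$. If the polynomial is zero in $Z_n^{l,m}$, this section vanishes on the dense open set where $I_N$ is reduced, and hence everywhere. So there is a natural map $Z_n^{l,m}\to H^0(W_0,\mathcal{E}_{l,m})$.

\begin{proposition}\label{prop:nested}
The map $Z_n^{l,m}\to R\Gamma(W_0,\mathcal{E}_{l,m})$ is an isomorphism.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $\eta\colon W_0\to H_n$ be the projection, and set $\mathcal{T}=B_n^{\otimes l}\otimes R\eta_*B_N^{\otimes m}$. Then $R\Gamma(W_0,\mathcal{E}_{l,m})=\Phi\mathcal{T}$. By Theorem~\ref{thm:haiman}(c), we must show that the cone $\mathcal{C}$ of the corresponding map $\Psi Z_n^{l,m}\to\mathcal{T}$ is zero.

We begin by describing $\mathcal{T}$. Let $\mathcal{I}\subset\OO_{H_n}[x,y]$ be the universal ideal. Then $W_0$ is the scheme of rank one quotients of $\mathcal{I}/(x,y)\mathcal{I}$, with universal quotient $L$. By the Hilbert--Burch theorem, this sheaf is locally presented by an $(e+1)\times e$ matrix with $e\le n$. Thus $W_0$ is locally cut out of $\PP^e\times H_n$ by $e$ linear forms, and it is a complete intersection because $\dim W_0=2n$. For $a\ge0$, the Koszul resolution of $L^a$ involves only the twists $\OO(a-i)$ with $i\le e$, which have no higher direct images. Hence $R\eta_*L^a$ is a sheaf, is a quotient of $\mathcal{I}^{\otimes a}$, and has projective dimension at most $n$.

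By \eqref{eq:L}, $B_N^{\otimes m}$ is filtered by bundles $L^a\otimes B_n^{\otimes(m-a)}$. The map from $\OO_{H_n}[x,y]^{\otimes m}$ respects the corresponding filtration by the sheaves $\mathcal{I}^{\otimes a}\otimes B_n^{\otimes(m-a)}$. It follows that $\mathcal{T}$ is a sheaf of projective dimension at most $n$, generated by the polynomials in $\mathsf{a}_1,\dots,\mathsf{a}_{l+m}$.

By Theorem~\ref{thm:haiman}(d), the graded $S$-module $Z_n^{l,m}$ has depth at least $n$, and so has projective dimension at most $n$. Therefore $\Psi Z_n^{l,m}$ is a complex of vector bundles in degrees $-n,\dots,0$. A polynomial $g$ in the points $\mathsf{a}_k$ is $\sym{n}$-invariant, so it defines an equivariant map $S\to Z_n^{l,m}$. The composite $\OO=\Psi S\to\Psi Z_n^{l,m}\to\mathcal{T}$ is the section $g$. Hence $\Psi Z_n^{l,m}\to\mathcal{T}$ is surjective in degree $0$. We conclude that $\mathcal{C}$ is locally a complex of vector bundles in degrees $-n-1,\dots,-1$. By the new intersection theorem, each component of its support has codimension at most $n$.

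Next we bound the support. As a complex of $S$-modules, $\Phi\mathcal{T}$ is the derived direct image of $B_n^{\otimes l}\otimes B_N^{\otimes m}$ along the proper map $X_n\times_{H_n}W_0\to\Spec S$. Take a nonzero point $(\mathsf{p}_1,\dots,\mathsf{p}_n)$. Suppose that $n_0<n$ of its entries lie at the origin, and that the others form clusters of equal points, of sizes $n_1,n_2,\dots$. Over a small analytic neighborhood of this point, $X_n\times_{H_n}W_0$ is the product of the corresponding space for $n_0$ with $X_{n_1}\times X_{n_2}\times\cdots$. The bundles $B_n$ and $B_N$ are the direct sums of their parts at the clusters. So both $Z_n^{l,m}$ and $\Phi\mathcal{T}$ are locally direct sums, over the assignments of the points $\mathsf{a}_k$ to clusters, of external tensor products. Our map is an isomorphism on the factor at the origin by induction, and on the other factors by Theorem~\ref{thm:haiman}(b).

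The cone of $Z_n^{l,m}\to\Phi\mathcal{T}$ is thus supported at $0\in\Spec S$. Hence $\mathcal{C}$ is supported on the ideals concentrated at the origin. These have codimension $n+1$ in $H_n$, so $\mathcal{C}=0$.
\end{proof}

\begin{corollary}\label{cor:vanishing}
We have $R^i\pi_*(P_n\otimes B_n^{\otimes l}\otimes L)=0$ for all $i>0$ and $l\ge0$.
\end{corollary}

\begin{proof}
Consider $0\to\mathcal{E}_{l,m}\otimes L\to\mathcal{E}_{l,m+1}\to\mathcal{E}_{l+1,m}\to0$. The restriction $Z_n^{l,m+1}\to Z_n^{l+1,m}$ is surjective. By Proposition~\ref{prop:nested}, the bundle $\mathcal{E}_{l,m}\otimes L$ has no higher cohomology on $W_0$, and hence none on $W$. Every positive power of the ample bundle $\det B_N$ is a direct summand of some $B_N^{\otimes m}$. The result follows from Serre vanishing and the Leray spectral sequence.
\end{proof}

\subsection{A neighborhood of one fiber}

Let $d$ be the number of corners of $\mu$. The monomials $m_s$ of the corners span the socle $V$ of $\CC[x,y]/I_\mu$. The fiber of $\pi$ over $o=(I_\mu,0)$ is the space $\PP\cong\PP^{d-1}$ of lines in $V$. Let $\RR$ be the local ring of $H_N\times\CC^2$ at $o$, and let $\Wt$ be the base change of $W$ to $\Spec\RR$.

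Let $U\subset H_N\times\CC^2$ be the affine open set on which the monomials $m_v$, for $v\in\mu$, form a basis of $B_N$. It is stable under the torus $(\CC^*)^2$ that defines the bigrading. Taking the coefficients of the corner monomials gives a map $B_N\to V\otimes\OO$ on $U$. Let $Q$ be the cokernel of the induced map $L\to V\otimes\OO$ on $\pi^{-1}(U)$. The description of $\Wt$ in part (a) below goes back to \cite{ES98}.

\begin{lemma}\label{lem:local}
The following hold.
\begin{enumerate}
\item[(a)] The scheme $\Wt$ is a complete intersection of $d+1$ linear forms in $\PP\times\Spec\RR$. The sheaves $L$ and $Q$ are the restrictions of $\OO(-1)$ and of the tautological quotient bundle.
\item[(b)] On $\Wt$, the bundle $Q$ is a direct summand of $B_n$.
\item[(c)] The ideal of $\PP$ in $\Wt$ has a finite resolution by sums of direct summands of tensor powers of $Q$.
\end{enumerate}
\end{lemma}

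\begin{proof}
(a) Regard $\omega=B_N^*$ as a sheaf on $H_N\times\CC^2$. A line in $B_N$ on which $x$ and $y$ act by scalars is the same as a rank one quotient of $\omega$, so $W$ is the scheme of such quotients. The stalk $\omega_o$ is minimally generated by $V^*$. Since $\omega\cong\mathcal{E}xt^2(B_N,\OO)$, its presentation matrix is the transpose of a Hilbert--Burch matrix $\mathsf{A}\colon V\otimes\RR\to\RR^{d+1}$ of the universal ideal. Thus $\Wt$ is given by the $d+1$ equations $\mathsf{A}v=0$. It has codimension $(d-1)+(2N+2)-2N=d+1$.

(b) The surjection from the free module $B_N^*\otimes\RR$ to $\omega_o$ factors through a retraction onto $V^*\otimes\RR$. The transpose is a section of $B_N\to V\otimes\OO$ that carries $L$ to $L$. It induces a section of $B_n\to Q$.

(c) We claim that the entries of $\mathsf{A}$ have linearly independent differentials at $o$. Let $\mathsf{A}_0$ be the minimal Hilbert--Burch matrix of $I_\mu$ over $\CC[x,y]$, and let $\mathsf{C}$ be a constant matrix of the same size. The maximal minors of $\mathsf{A}_0+\varepsilon\mathsf{C}$ define a flat deformation of $I_\mu$ over $\CC[\varepsilon]/(\varepsilon^2)$. This gives a tangent vector to $H_N\times\{0\}$ at $o$ that depends linearly on $\mathsf{C}$. The ideal of entries of $\mathsf{A}$ is a Fitting ideal, so it pulls back along this vector to the ideal of entries of $\varepsilon\mathsf{C}$. Hence the $d(d+1)$ differentials have no common nonzero root on the $d(d+1)$-dimensional space of matrices $\mathsf{C}$. This proves the claim.

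Complete the entries of $\mathsf{A}$ to a regular system of parameters of $\RR$ by $e=2N+2-d(d+1)$ further elements. On $\Wt$, the map $\mathsf{A}$ factors through $Q$. Hence the ideal of $\PP$ is the image of a map $Q^{\oplus(d+1)}\oplus\OO^{\oplus e}\to\OO$. The source has rank $2N-d+1$, which is the codimension of $\PP$. The Koszul complex is therefore the required resolution.
\end{proof}

\begin{proposition}\label{prop:splitting}
There are bigraded $\sym{n}$-modules $E_0,\dots,E_{d-1}$ and an equivariant map on $\pi^{-1}(U)$,
\[
\bigoplus_{j=0}^{d-1}E_j\otimes\Lambda^jQ\longrightarrow P_n,
\]
that is an isomorphism on $\Wt$.
\end{proposition}

\begin{proof}
Let $\mathcal{G}=P_n\otimes L\otimes\Lambda^bQ$, for any $b$. By Corollary~\ref{cor:vanishing} and Lemma~\ref{lem:local}(b), the bundles $\mathcal{G}\otimes Q^{\otimes l}$ have no higher cohomology on $\Wt$. Lemma~\ref{lem:local}(c) then gives
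\begin{equation}\label{eq:restrict}
H^i(\PP,\mathcal{G})=0\ \text{ for }i>0,\qquad H^0(\Wt,\mathcal{G})\twoheadrightarrow H^0(\PP,\mathcal{G}).
\end{equation}

Write $P=P_n|_\PP$, and let $1\le k\le d$. Tensor the exact sequence
\[
0\to\OO(1-k)\to\Sym^{k-1}V\otimes\OO\to\Sym^{k-2}V\otimes Q\to\dots\to\Lambda^{k-1}Q\to0
\]
with $P(-1)$. By \eqref{eq:restrict}, we get $H^i(P(-k))=0$ for $i\ge k$. By \eqref{eq:L}, $\det B_n$ restricts to $\OO(1)$, so $P^*\cong P(-1)$. Serre duality gives
\[
H^i(P(-k))^*\cong H^{d-1-i}\big(P(-(d+1-k))\big),
\]
and the right side vanishes for $i\le k-2$. So $P(-k)$ has cohomology only in degree $k-1$.

Beilinson's spectral sequence for $P(-1)$ has terms $H^i(P(-1-b))\otimes\Omega^b(b)$, for $0\le b<d$, in total degree $i-b$. It is concentrated in total degree zero. Hence $P$ has an equivariant filtration whose quotients are sums of the bundles $\Omega^b(b+1)\cong\Lambda^{d-1-b}Q$. There are no nontrivial extensions among these bundles, and $(\CC^*)^2\times\sym{n}$ is reductive. So there is an equivariant isomorphism
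\begin{equation}\label{eq:fiber-splitting}
\bigoplus_jE_j\otimes\Lambda^jQ|_\PP\cong P.
\end{equation}

On $\Wt$ we have $\mathcal{H}om(\Lambda^jQ,P_n)\cong P_n\otimes L\otimes\Lambda^{d-1-j}Q$. By \eqref{eq:restrict}, the map \eqref{eq:fiber-splitting} lifts to $\Wt$. After multiplication by a function on $U$ with value $1$ at $o$, the lift extends to $\pi^{-1}(U)$. Projecting to invariants makes it equivariant. It is an isomorphism along the closed fiber of the proper map $\Wt\to\Spec\RR$, and hence on all of $\Wt$.
\end{proof}

The line $\CC m_s\in\PP$ is the pair $I_\mu\subset I_{\mu/s}$. Taking the fiber of \eqref{eq:fiber-splitting} there gives
\begin{equation}\label{eq:corner}
\Ht_{\mu/s}=\sum_j\Frob(E_j)\,e_j(\chi_{s'}:s'\ne s),
\end{equation}
where $s'$ runs over the corners of $\mu$ and $e_j$ is the elementary symmetric polynomial.

\section{The characters of punctured partitions}\label{sec:characters}

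We now describe $R_\mu$ as a module over $\CC[x,y]$, where $x$ and $y$ act as $x_N$ and $y_N$.

\begin{definition}
Let $\omega_\mu=(\CC[x,y]/I_\mu)^*$, with basis $\{m_v^*\}_{v\in\mu}$ dual to the monomials. The element $m_v^*$ has character $\chi_v^{-1}$. We have $m_um_v^*=m_{v-u}^*$ if $v\ge u$, and $m_um_v^*=0$ otherwise. Set
\[
\ell_\mu=\sum_{\text{corners }s}m_s^*\otimes m_s\in\omega_\mu\otimes V.
\]
Let $N_j(\mu)$ be the $\CC[x,y]$-submodule of $\omega_\mu\otimes\Lambda^{j+1}V$ generated by $\ell_\mu\wedge\Lambda^jV$.
\end{definition}

For instance, $N_0(\mu)\cong\CC[x,y]/I_\mu$ and $N_{d-1}(\mu)=\omega_\mu\otimes\Lambda^dV$, while $N_j(\mu)=0$ for $j\ge d$.

\begin{theorem}\label{thm:structure}
There is a bigraded, $\sym{n}$-equivariant isomorphism of $\CC[x,y]$-modules
\begin{equation}\label{eq:structure}
R_\mu\cong\bigoplus_{j=0}^{d-1}E_j\otimes N_j(\mu).
\end{equation}
Moreover, for every $j\ge0$,
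\begin{equation}\label{eq:chN}
\ch N_j(\mu)=\sum_{\text{corners }s}\kappa_s(0,0)\,e_j(\chi_{s'}:s'\ne s).
\end{equation}
\end{theorem}

\begin{proof}
Let $\mathcal{G}=\Lambda^aQ\otimes L^{-e}$, with $0\le a<d$ and $e\in\{0,1\}$. By Lemma~\ref{lem:local}(a), $\mathcal{G}$ has a Koszul resolution on $\PP\times\Spec\RR$. Its $k$th term, for $0\le k\le d+1$, is a sum of copies of $\Omega^b(b+1+e-k)$, where $b=d-1-a$. By Bott's formula, this bundle can have cohomology in degree $i$ only if
\[
i=0,\ k\le e;\qquad\text{or}\quad i=b,\ k=b+1+e;\qquad\text{or}\quad i=d-1,\ k=d+1.
\]
In each case $-2\le i-k\le0$, and $i-k=0$ only when $i=k=0$. Hence $R\Gamma(\Wt,\mathcal{G})$ is represented by a complex of free $\RR$-modules in degrees $-2,-1,0$. Its homology is supported on the image of $\pi$, which has codimension two and is finite over $H_N$. By the acyclicity lemma, $\mathcal{G}$ has no higher cohomology and $H^0(\Wt,\mathcal{G})$ is Cohen--Macaulay of dimension $2N$. In particular, this module is flat over $H_N$. It is generated by $H^0(\PP,\mathcal{G})$.

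It follows that $\mathcal{N}_j=H^0(\Wt,\Lambda^jQ)$ is generated by $\Lambda^jV$, and that $\omega_o\to H^0(\Wt,L^{-1})$ is surjective. The latter map is also injective, since it is an isomorphism where $I_N$ is reduced and $\omega_o$ is flat over $H_N$. Now take sections of the exact sequence
\[
0\to\Lambda^jQ\to\Lambda^{j+1}V\otimes L^{-1}\to\Lambda^{j+1}Q\otimes L^{-1}\to0,
\]
whose first map is the wedge product with the tautological section. By flatness, the resulting sequence stays exact on the fiber over $I_\mu\in H_N$. So the fiber of $\mathcal{N}_j$ embeds in $\omega_\mu\otimes\Lambda^{j+1}V$, and its image is $N_j(\mu)$. The isomorphism \eqref{eq:structure} now follows from \eqref{eq:push} and Proposition~\ref{prop:splitting}.

By flatness and the projection formula,
\[
(1-q)(1-t)\ch N_j(\mu)=\sum_i(-1)^i\ch\operatorname{Tor}^\RR_i(\mathcal{N}_j,\CC)
\]
is the equivariant Euler characteristic of $\Lambda^jQ$ tensored with the derived pullback under $\pi$ of the residue field at $o$. The homology sheaves of that pullback are coherent sheaves on $\PP$. The torus-fixed points of $\PP$ are the lines $\CC m_s$, so localization gives
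\[
\ch N_j(\mu)=\sum_s\lambda_s\,e_j(\chi_{s'}:s'\ne s)
\]
for some $\lambda_s\in\mathbb{Q}(q,t)$ that do not depend on $j$. By \eqref{eq:structure} and \eqref{eq:corner}, the restriction of $R_\mu$ to $\sym{n}$ has Frobenius series $\sum_s\lambda_s\Ht_{\mu/s}$. This series is also $p_1^\perp\Ht_\mu$. The $\Ht_{\mu/s}$ are linearly independent, so \eqref{eq:known} gives $\lambda_s=\kappa_s(0,0)$.
\end{proof}

The next lemma is an observation of \cite{BBGHT99}, restated for the ring $R_\mu$.

\begin{lemma}\label{lem:ideal}
We have $C_{\mu/u}=\chi_u^{-1}\Frob(m_uR_\mu)$, where $m_uR_\mu$ is regarded as an $\sym{n}$-module.
\end{lemma}

\begin{proof}
The operators $\sum_{i=1}^N\partial_{x_i}$ and $\sum_{i=1}^N\partial_{y_i}$ kill $\Delta_\mu$, because moving a box of $\mu$ left or down gives a repeated or a zero column in the determinant. Hence every derivative of $\Delta_\mu$ is invariant under translation, and is determined by its restriction to $x_N=y_N=0$. For the same reason, $S\to R_\mu$ is surjective.

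Let $u=(c,r)$. Expanding along the last row shows that $\partial_{x_N}^c\partial_{y_N}^r\Delta_\mu$ restricts to $\pm c!\,r!\,\Delta_{\mu/u}$. So $g\in S$ satisfies $gm_u=0$ in $R_\mu$ if and only if $g\in\Ann(\Delta_{\mu/u})$. Thus $m_uR_\mu$ is $S/\Ann(\Delta_{\mu/u})$ with its grading shifted by $\chi_u$. Finally, $M_{\mu/u}$ is the orthogonal complement of $\Ann(\Delta_{\mu/u})$ under the pairing given by differentiation, so it has the same Frobenius series as this quotient.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fillings}]
Let $\tau$ be the shadow of $u$, translated to the origin. Then $\tau\subseteq\mu$, and $\omega_\tau$ is a submodule of $\omega_\mu$. Write $V=V'\oplus V''$, where $V'$ is spanned by the corners $s\ge u$ and $V''$ by the others. The element
\[
m_u\ell_\mu=\sum_{s\ge u}m_{s-u}^*\otimes m_s\in\omega_\tau\otimes V'
\]
is $\ell_\tau$, once $V'$ is identified with the socle for $\tau$ by $m_s\mapsto m_{s-u}$. Therefore
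\[
m_uN_j(\mu)\cong\bigoplus_iN_i(\tau)\otimes\Lambda^{j-i}V'',
\]
where the grading of the $i$th summand is shifted by $\chi_u^{i+1}$. Apply \eqref{eq:chN} to $\tau$, whose Pieri coefficients are the $\kappa_s(u)$. We get
\begin{align*}
\chi_u^{-1}\ch\big(m_uN_j(\mu)\big)
&=\sum_{s\ge u}\kappa_s(u)\sum_ie_i(\chi_{s'}:s'\ge u,\ s'\ne s)\,e_{j-i}(\chi_{s'}:s'\not\ge u)\\
&=\sum_{s\ge u}\kappa_s(u)\,e_j(\chi_{s'}:s'\ne s).
\end{align*}
Multiply by $\Frob(E_j)$ and sum over $j$. The left side becomes $C_{\mu/u}$ by \eqref{eq:structure} and Lemma~\ref{lem:ideal}. The right side becomes $\sum_{s\ge u}\kappa_s(u)\Ht_{\mu/s}$ by \eqref{eq:corner}. This proves \eqref{eq:main}, and Proposition~\ref{prop:agree} gives \eqref{eq:fillings}.

At $q=t=1$, each inner sum in \eqref{eq:fillings} is $(z_1+z_2+\cdots)^n$, the Frobenius characteristic of the regular representation. There is one such sum for each box in the shadow of $u$.
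\end{proof}

\begin{example}
Let $\mu$ have row lengths $(3,2)$, and let $u=(1,0)$. The shadow has shape $\tau=(2,1)$. Here \eqref{eq:corner} reads $\Ht_{22}=\phi+t\psi$ and $\Ht_{31}=\phi+q\psi$, with
\[
\phi=s_4+(q+t)s_{31}+q^2s_{22}+qts_{211},\qquad
\psi=qs_{31}+ts_{22}+(q^2+qt)s_{211}+q^2ts_{1111}.
\]
Theorem~\ref{thm:main} gives $C_{\mu/u}=(1+q+t)\phi+(q+t+qt)\psi$. The dimension is $72=3\cdot4!$.
\end{example}

Each inner sum in \eqref{eq:fillings} is itself the character of a module. Set $M_{\mu/v}=0$ for $v\notin\mu$. The operators $\sum_{i=1}^n\partial_{x_i}$ and $\sum_{i=1}^n\partial_{y_i}$ move the hole of $\Delta_{\mu/(c,r)}$ one step right and one step up, respectively, up to a nonzero scalar. Hence $M_{\mu/(c+1,r)}\subseteq M_{\mu/(c,r)}$, and $\sum_i\partial_{y_i}$ maps $M_{\mu/(c,r)}$ onto $M_{\mu/(c,r+1)}$. Let $\mathcal{K}_{c,r}$ be the kernel of this map. The quotient $\mathcal{K}_{c,r}/\mathcal{K}_{c+1,r}$ is one of the \vocab{atoms} of \cite{BBGHT99}. Taking differences in \eqref{eq:fillings} gives its character.

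\begin{corollary}
For every $v=(c,r)\in\mu$, the atom $\mathcal{K}_{c,r}/\mathcal{K}_{c+1,r}$ is a regular representation of $\sym{n}$, and
\[
\Frob(\mathcal{K}_{c,r}/\mathcal{K}_{c+1,r})=\sum_{T\in\mathcal{F}(v)}q^{\inv(T)}t^{\maj(T)}\mathbf{z}^T.
\]
\end{corollary}

Aval \cite{Ava02} conjectured an extension of the dimension formula to the sum of the modules obtained by deleting any $k$ boxes from a shadow. Our argument covers only $k=1$.

\begin{question}
Do fillings with $k$ punctures give the characters of Aval's modules?
\end{question}

\end{document}
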